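\documentclass[oneside,reqno,12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\sL{\mathsf{L}}
\def\sm{\mathsf{m}}
\def\st{\mathsf{t}}
\def\eps{\varepsilon}
\def\Per{\operatorname{Per}}

\begin{document}
\title[Phase separation of a dilute Bose--Bose mixture]{Phase separation and interface tension of a dilute Bose--Bose mixture in the thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the ground state of the many-body Schr\"odinger operator for two species of bosons in three dimensions, when the scattering lengths satisfy $a_{12}^2>a_{11}a_{22}$. We prove that, at all sufficiently small fixed densities, the species separate completely in the thermodynamic limit, and that the energy density is given exactly by the Maxwell construction. We then determine the term of surface order in the ground state energy. In the dilute limit, and uniformly in the size of the box, it is the Gross--Pitaevskii interface tension times the least possible area of the interface. The region occupied by each species solves the isoperimetric problem. No symmetry between the species is assumed.
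\end{abstract}
\maketitle

\section{Introduction}

\subsection{The problem}
Two Bose--Einstein condensates which repel each other strongly enough occupy different regions of space, separated by a thin wall. The mathematical theory of this wall starts from the Gross--Pitaevskii energy. Here we derive the separation, and the energy of the wall, from the many-body problem in an arbitrarily large box.

Consider $N_1$ bosons of species $1$ and $N_2$ bosons of species $2$ in the torus $\R^3/\sL\Z^3$, with Hamiltonian
\begin{equation}\label{ham}
\sum_i-\Delta_{x_i}+\sum_{i<k}v_{j(i)j(k)}(x_i-x_k),
\end{equation}
where $j(i)$ is the species of particle $i$. The potentials $v_{11}$, $v_{22}$ and $v_{12}=v_{21}$ are fixed, nonnegative, radial, bounded, compactly supported and nonzero. Their scattering lengths are defined by
\begin{equation}\label{scat}
g_{jj'}=8\pi a_{jj'}=\inf\Big\{\int_{\R^3}2|\nabla f|^2+v_{jj'}f^2:\ 1-f\in C_c^\infty(\R^3)\Big\}.
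\end{equation}
We assume throughout that
\begin{equation}\label{immis}
\Lambda=\frac{a_{12}}{\sqrt{a_{11}a_{22}}}>1 .
\end{equation}
The ground state is unique, positive and translation invariant. Let $E_\sL(N_1,N_2)$ be its energy. The limit $e(\rho_1,\rho_2)$ of $\sL^{-3}E_\sL(N_1,N_2)$, as $\sL\to\infty$ and $N_j/\sL^3\to\rho_j$, exists and is convex, by the standard arguments of \cite{Ru}.

The Gross--Pitaevskii description is based on the function
\begin{equation}\label{W}
W(\nu)=\frac12\big(\sqrt{g_{11}}\,\nu_1+\sqrt{g_{22}}\,\nu_2-1\big)^2+\big(g_{12}-\sqrt{g_{11}g_{22}}\big)\nu_1\nu_2,\qquad \nu_1,\nu_2\ge0 .
\end{equation}
It vanishes only at $(\nu_1^*,0)$ and $(0,\nu_2^*)$, where $\nu_j^*=g_{jj}^{-1/2}$. Write $u_j^*=\sqrt{\nu_j^*}$ and $u^2=(u_1^2,u_2^2)$. The Gross--Pitaevskii interface tension is
\begin{equation}\label{sigma}
\sigma=\inf\Big\{\int_\R|u'|^2+W(u^2):\ u(-\infty)=(0,u_2^*),\ u(+\infty)=(u_1^*,0)\Big\}.
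\end{equation}

We want to find $\sigma$ in the behaviour of $E_\sL$. The obstacle is that an interface contributes an energy of order $\sL^2$, whereas every known low density expansion has an error of order $\sL^3$. When $\sL\to\infty$ at fixed density, this error hides the interface.

\subsection{Main results}
The first theorem is an exact statement at fixed density.

\begin{thm}\label{thmSep}
There is $\rho_0>0$ such that, for all $\rho_1,\rho_2\in(0,\rho_0)$,
\begin{equation}\label{maxwell}
e(\rho_1,\rho_2)=\min_{0<\alpha<1}\Big\{\alpha\, e\Big(\frac{\rho_1}{\alpha},0\Big)+(1-\alpha)\,e\Big(0,\frac{\rho_2}{1-\alpha}\Big)\Big\}.
\end{equation}
Moreover, let $\sL\to\infty$ and $N_j/\sL^3\to\rho_j$. For every fixed ball, the probability in the ground state that it contains particles of both species tends to zero.
\end{thm}

Thus neither gas dissolves any positive concentration of the other. Our main result gives the next term of the energy. Let $I(\alpha)$ be the least perimeter of a subset of $\R^3/\Z^3$ of volume $\alpha$.

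\begin{thm}\label{thmMain}
Put $\rho_j=N_j/\sL^3$ and $\varrho=\sqrt{g_{11}}\rho_1+\sqrt{g_{22}}\rho_2$. Along any sequence such that
\begin{equation}\label{regime}
\varrho\to0,\qquad \varrho\,\sL^2\to\infty,\qquad \sqrt{g_{11}}\,\rho_1/\varrho\to\alpha\in(0,1),
\end{equation}
we have
\begin{equation}\label{expansion}
E_\sL(N_1,N_2)=e(\rho_1,\rho_2)\,\sL^3+\big(\sigma I(\alpha)+o(1)\big)\varrho^{3/2}\,\sL^2 .
\end{equation}
\end{thm}

The second condition in \eqref{regime} says that the box is much wider than the wall. There is no upper bound on $\sL$, so the thermodynamic limit may be taken first. We can also say where the particles are.

\begin{thm}\label{thmShape}
Assume \eqref{regime}, and let the positions be distributed according to the ground state. The pair of empirical measures $N_j^{-1}\sum_{j(i)=j}\delta_{x_i/\sL}$, $j=1,2$, converges in probability, for the weak topology, to the set
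\[
\Big\{\Big(\frac{1_\Omega\,dx}{\alpha},\frac{1_{\Omega^c}\,dx}{1-\alpha}\Big):\ \Omega\subset\R^3/\Z^3,\ |\Omega|=\alpha,\ \Per(\Omega)=I(\alpha)\Big\}.
\]
\end{thm}

For small $\alpha$ these sets are balls \cite{MJ}, so that the rarer species forms one round droplet.

If $a_{11}=a_{22}=a$, a change of variables gives $\sigma=2(8\pi a)^{-1/4}\sigma_\Lambda$, where
\[
\sigma_\Lambda=\inf\int_\R\frac12|u'|^2+\frac14(1-|u|^2)^2+\frac{\Lambda-1}{2}u_1^2u_2^2
\]
and $u$ joins $(0,1)$ to $(1,0)$. Aftalion and Sourdis \cite{AS} proved uniqueness of the minimizer up to translations, and obtained the expansion of $\sigma_\Lambda$ about $2\sqrt2/3$ as $\Lambda\to\infty$. Theorem \ref{thmMain} gives this constant a many-body meaning.

\begin{cor}
If $a_{11}=a_{22}=a$, then under \eqref{regime}, with $\rho=\rho_1+\rho_2$,
\[
E_\sL(N_1,N_2)=e(\rho_1,\rho_2)\,\sL^3+\big(2\sigma_\Lambda I(\alpha)+o(1)\big)\rho\sqrt{8\pi a\rho}\ \sL^2 .
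\]
\end{cor}

\subsection{Main steps of the proofs}
We never approximate the bulk energy. Away from the interface we compare with the exact ground states of the two pure gases, and we use the dilute approximation only near the interface.

The key estimate, Proposition \ref{proLS}, concerns a single gas. In any state, the energy in a union of cubes is at least the exact bulk value, up to a \emph{small} multiple of the energy in the adjacent cubes. To prove it, we minimize an energy with a variable weight and show that the minimizer is locally in equilibrium everywhere. This uses a way of gluing many-body states, in which particles are deleted at random and replaced by a Poisson process.

Next we show that rare particles of one species, immersed in the other, each cost a positive energy. Reaching the threshold $\Lambda=1$ requires part of the kinetic energy of the host gas. We extract it, with no loss in the bulk, by a ground state transformation.

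Finally, the ground state is a superposition of interfaces in different positions. We separate these by a partition of unity in configuration space. It records the interfaces but ignores density fluctuations inside a pure phase, so the localization error is not of volume order.

\subsection{Physical motivation and known results}
Condition \eqref{immis} and the tension \eqref{sigma} are mean field predictions \cite{AC,Ti,VS}. At the Gross--Pitaevskii level, the wall is studied in \cite{ABCP,AS}, and the reduction to a perimeter problem in \cite{AL,GM,GL}.

For one species, the leading term of the many-body energy is due to Dyson \cite{Dy} and Lieb and Yngvason \cite{LY}; see \cite{FS} for the next term. Michelangeli, Nam and Olgiati \cite{MNO} derived the two-component Gross--Pitaevskii energy under the miscibility condition $\Lambda\le1$, for a system whose size is comparable to the healing length. Olivieri \cite{Ol} obtained a second order expansion for miscible mixtures. Phase separation in the continuum is known for the Widom--Rowlinson model \cite{RuWR} and a quantum version of it \cite{Io}, at positive temperature and without interaction between like particles. We know of no earlier proof of \eqref{maxwell} for general dilute mixtures satisfying \eqref{immis}, nor of a determination of the surface term.

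Several of our tools are classical. Lemma \ref{lemDyson} adapts the method of \cite{Dy,LY} to the presence of drifts. The trial states use Jastrow factors and the usual bounds on correlation functions of repulsive gases \cite{Ru}. Section \ref{secContours} combines IMS localization with a Peierls argument and the Modica--Mortola bound \cite{Ba,Mo}. The order of limits in Theorem \ref{thmMain} follows the theory of surface tension for classical Kac potentials \cite{BBBP}. We do not use Bose--Einstein condensation in the thermodynamic limit, for which see the recent preprint \cite{OA}.

\begin{rem}
The threshold in \eqref{immis} cannot be lowered. If $\Lambda<1$, Proposition \ref{proGlue} with a constant profile shows that \eqref{maxwell} fails for small $\rho_1=\rho_2$. We do not treat hard cores or unequal masses. Nor do we claim that the coefficient of $\sL^2$ converges at fixed density: Theorem \ref{thmMain} controls its upper and lower limits.
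\end{rem}

\subsection{Outline of the paper}
Section \ref{secTrial} constructs the trial states, and Section \ref{secCube} gives local lower bounds. Sections \ref{secPure}, \ref{secImp} and \ref{secContours} deal with pure phases, impurities and interfaces. Theorem \ref{thmSep} is proved in Section \ref{secSep}, and Theorems \ref{thmMain} and \ref{thmShape} in Section \ref{secMain}.

\subsection{Notation}
We divide lengths by a large number $n$ and multiply energies by $n^2$. The torus becomes $\T=\R^3/L\Z^3$ with $L=\sL/n$. The potentials become $v^n(x)=n^2v(nx)$, for which the infimum in \eqref{scat} is $g/n$. The relevant densities are of order $n$.

In Sections \ref{secTrial}--\ref{secContours} we fix an \emph{admissible sequence} of parameters:
\[
n\to\infty,\qquad L\in\mathbb N,\quad L\to\infty,\qquad \mu_j\to\sqrt{g_{jj}}\quad(j=1,2).
\]
No relation between $n$ and $L$ is assumed, and all statements hold far enough along the sequence. The symbols $o(\cdot)$ may depend on auxiliary parameters such as $\ell,\delta,\eps$, which stay fixed along the sequence. In inequalities asserted for all states, they are uniform in the state. Constants $c,C>0$ depend only on the potentials unless indicated.

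Cubes have sides parallel to the axes, and $d_\infty$ is the distance in the maximum norm. If $1/\ell\in\mathbb N$, an \emph{$\ell$-cube} is a cell of the grid $\ell\Z^3$. If $G$ is a union of $\ell$-cubes, $G^+$ is the union of the $\ell$-cubes which touch $G$.

A \emph{state} is a nonnegative normalized vector $\Psi$ of Fock space, with finite energy and mean particle number. We regard $\Psi^2$ as the law of a random configuration, with expectation $\E$, and put $s_i=\nabla_i\Psi/\Psi$. Let $N_j(U)$ be the number of particles of species $j$ in $U$, let $\rho_j(x)$ be their mean density, and let $\nu_j(q)=N_j(q)/(n|q|)$ for a cube $q$. The energy in $U$ is
\[
H(U)=\E\sum_{x_i\in U}\Big(|s_i|^2+\frac12\sum_{k\ne i}v^n_{j(i)j(k)}(x_i-x_k)\Big)=H_1(U)+H_2(U)+V(U),
\]
where $V$ collects the terms containing $v_{12}$. The exact pressures of the pure gases are
\[
p_j=p_j^L(\mu_j)=L^{-3}\sup_\Psi\big(\mu_j\E N_j(\T)-H_j(\T)\big),\qquad p=\max(p_1,p_2).
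\]
We will work with the excess energies $K$ and the positive quantities $S$:
\begin{align*}
K_j(U)&=H_j(U)-\mu_j\E N_j(U)+p_j|U|,& S_j(U)&=H_j(U)+\E N_j(U)+n|U|,\\
K(U)&=H(U)-\sum_j\mu_j\E N_j(U)+p|U|,& S(U)&=H(U)+\sum_j\E N_j(U)+n|U|.
\end{align*}
These are measures in $U$ and quadratic forms in $\Psi$. By definition, $K_j(\T)\ge0$. Any inequality between such forms for one species may be applied conditionally on the positions of the other species.

\section{The trial states}\label{secTrial}

\subsection{Cutting a state}
Consider one species. Fock space is $L^2(dX)$, where $X$ is a finite subset of $\T$ and $dX=\sum_N\frac1{N!}dx_1\cdots dx_N$. With $\Psi_x(X)=\Psi(X\cup\{x\})$, the particle density is $\rho(x)=\|\Psi_x\|^2$ and the kinetic energy density is $\st(x)=\|\nabla_x\Psi_x\|^2$.

\begin{lem}\label{lemCut}
Let $\vartheta:\T\to[0,\pi/2]$ and $\phi\ge0$ be Lipschitz. Keep each particle $x$ of $\Psi$ independently with probability $\cos^2\vartheta(x)$, and add an independent configuration $X'$. Assume that, in an open set $U$, $X'$ is a Poisson process of intensity $n\phi^2\sin^2\vartheta$, independent of $X'\setminus U$. Let $(\Psi')^2$ be the resulting law. Then, in $U$,
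\begin{equation}\label{cut1}
\sqrt{\st'}\le\big(\st\cos^2\vartheta+n|\nabla\phi|^2\sin^2\vartheta\big)^{1/2}+|\nabla\vartheta|\,D ,
\end{equation}
where $D^2=\rho$ if $\phi=0$. In general, if $q,q'$ are touching $\delta$-cubes with $\vartheta=\pi/2$ on $q'$, and $Q$ is the smallest box containing both, then
\begin{equation}\label{cut2}
\int_qD^2\le C\delta^2\int_Q\big(\st+n|\nabla\phi|^2\big)+Cn\int_{q'}\E\big(\sqrt{\nu(q')}-\phi\big)^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $T$ be the operator on densities defined by this procedure. It is linear, positive and preserves integrals. Hence
\begin{equation}\label{hell}
\big\|\sqrt{Tf^2}-\sqrt{Th^2}\big\|\le\|f-h\| .
\end{equation}
Deleting particles sends $F$ to $\prod_{x\in X}\cos^2\vartheta(x)\int F(X\cup Y)\prod_{y\in Y}\sin^2\vartheta(y)\,dY$. Adding a configuration of law $G$ sends $F$ to $\sum_{Y\subset X}F(Y)G(X\setminus Y)$. These formulas give, for $x\in U$,
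\[
(\Psi'_x)^2=A_x^2\cos^2\vartheta+B_x^2\sin^2\vartheta,\qquad A_x=\sqrt{T\Psi_x^2},\quad B_x=\sqrt n\,\phi(x)\Psi' .
\]
Differentiate in $x$. Since $\sin\vartheta\cos\vartheta\,(A_x+B_x)\le\Psi'_x$, and $\|\nabla_xA_x\|^2\le\st(x)$ by \eqref{hell}, we obtain \eqref{cut1} with $D(x)=\|A_x-B_x\|$.

Put $\bar A^2=|q'|^{-1}\int_{q'}A_y^2\,dy$. Poincar\'e's inequality gives $\int_q\|A_x-\bar A\|^2\le C\delta^2\int_Q\st$. All particles in $q'$ are deleted, so $\bar A^2=T(n\nu(q')\Psi^2)$. By \eqref{hell},
\[
\|\bar A-B_y\|^2\le n\,\E\big(\sqrt{\nu(q')}-\phi(y)\big)^2 .
\]
Finally $\|B_y-B_x\|^2=n(\phi(y)-\phi(x))^2$. Averaging over $y\in q'$ proves \eqref{cut2}.
\end{proof}

\subsection{Gluing states to a prescribed profile}
Let $F_1,\dots,F_m$ (possibly none) be unions of $\delta$-cubes at mutual $d_\infty$-distance at least $10\delta$. To each we attach a state $\Psi^a$ of a single species $j_a$, and we mark its quantities with a superscript $a$. Put
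\[
Z_a=\{d_\infty(\cdot,\partial F_a)\le3\delta\},\qquad O=\T\setminus\bigcup_aF_a,\qquad \vartheta_a=\frac\pi2\big(1-d_\infty(\cdot,F_a^c)/\delta\big)_+ .
\]
The state $\Psi^a$ may live on another torus containing a copy of $F_a\cup Z_a$. Let $\phi=(\phi_1,\phi_2)$ be nonnegative and bounded in $W^{1,\infty}$ along the sequence, with $\phi_j=0$ on $F_a\cup Z_a$ if $j\neq j_a$.

\begin{pro}\label{proGlue}
There is a state with the following properties.
\begin{enumerate}
\item[(i)] On $F_a\setminus Z_a$ its densities are those of $\Psi^a$, and $H\le H^a$ as measures.
\item[(ii)] On $O\setminus\bigcup Z_a$ we have $\rho_j=(1+o(1))n\phi_j^2$ and
\[
H\le n\Big(|\nabla\phi|^2+\frac12\sum_{j,j'}g_{jj'}\phi_j^2\phi_{j'}^2+o(1)\Big)dx .
\]
\item[(iii)] $S(Z_a)\le C\mathcal R_a$, where
\[
\mathcal R_a=S^a_{j_a}(Z_a)+\int_{Z_a}\big(n|\nabla\phi|^2+n|\phi|^4+|\phi|^2\rho^a\big)+\frac n{\delta^2}\sum_{q\subset Z_a}\int_q\E^a\Big(\sqrt{\nu_{j_a}(q)}-\phi_{j_a}\Big)^2
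\]
and the sum is over $\delta$-cubes.
\item[(iv)] Its particles are those of the $\Psi^a$, kept with probabilities $\cos^2\vartheta_a$, together with added ones. The number of added particles of species $j$ differs in mean from $J_j=n\int(1-\sum_a\cos^2\vartheta_a)\phi_j^2$ by $o(J_j)+O(\sqrt{J_j})$.
\end{enumerate}
\end{pro}

\begin{proof}
Take independent samples of the $\Psi^a$, delete particles as in (iv), and add independent Poisson processes of intensities $n(1-\sum_a\cos^2\vartheta_a)\phi_j^2$. Lemma \ref{lemCut}, used near each $F_a$, gives the kinetic part of (i) and (iii). The interaction between kept particles has not increased. The mean potential created by the added ones is at most $C|\phi|^2+o(1)$, because $\int v^n=O(1/n)$. So (i) and (iii) hold at this stage.

We now insert correlations in $O$. Fix $\eps>0$ and radial, Lipschitz, compactly supported $h_{jj'}$ with values in $[0,1]$, such that $1-h_{jj'}$ is within $\eps$ of the infimum in \eqref{scat}. With $\chi=\min(1,d_\infty(\cdot,O^c)/\delta)$, multiply the wave function by
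\[
\prod_{i<k}f_{ik},\qquad f_{ik}=1-\chi(x_i)\chi(x_k)h_{j(i)j(k)}\big(n(x_i-x_k)\big),
\]
and normalize. The configurations in $O$ and in $O^c$ were independent, and the factor involves only the former. Hence the law and the kinetic energy in $O^c$ do not change.

In $O$, a correlation function of the new law is the product of three things: the intensities $n\phi^2$ at the given points, the factors $f^2$ between these points, and the expected product of the factors $f^2$ joining them to the other particles. This expectation lies between $1-O(n^{-2})$ and $1$, since $\int(1-f^2)=O(n^{-3})$. This proves the assertion on $\rho_j$ and, by computing a variance, (iv).

Now expand $|s_i|^2=|\nabla\log\phi_{j(i)}+\sum_k\nabla_i\log f_{ik}|^2$. The mixed terms contribute $o(n)$ to the energy density, since $n\int|\nabla f|=O(1/n)$. The squares and the interaction give at most
\[
n|\nabla\phi(x)|^2+n^2\sum_{j,j'}\phi_j^2(x)\int\phi_{j'}^2(y)\Big(|\nabla_xf|^2+\frac12v^n_{jj'}f^2\Big)dy .
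\]
The last term is at most $Cn|\phi|^4+o(n)$ everywhere. Outside $\bigcup Z_a$ it is at most $\frac n2\sum(g_{jj'}+\eps)\phi_j^2\phi_{j'}^2+o(n)$. We let $\eps\to0$ slowly along the sequence.
\end{proof}

\section{The energy in a small cube}\label{secCube}

\subsection{A Dyson inequality with drifts}
In the next lemma $q$ is a cube of side $\ell$. The function $\psi\ge0$ is normalized in $L^2(q^N)$ and belongs to $H^1(q^N)$. No symmetry or boundary condition is imposed.

\begin{lem}\label{lemDyson}
Given $\tau,\beta>0$, the following holds for each sufficiently small $\ell$ and all large $n$. Let $N\le\beta n\ell^3$, let $\mathcal P$ be a set of pairs $(i,k)$ with $i<k$, and let $b_i:q^N\to\R^3$ be Borel. Assume that, for $(i,k)\in\mathcal P$, $|b_k|\le\beta$ and $b_i$ does not depend on $x_k$. Then
\begin{multline*}
\E\Big[\sum_i|s_i-b_i|^2+\sum_{\mathcal P}v^n_{j(i)j(k)}(x_i-x_k)\Big]\\
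\ge\sum_{\mathcal P}\frac{g_{j(i)j(k)}}{n\ell^3}-\tau\sum_{k\in\mathcal K}\E(1+|s_k|^2)-\tau\sum_id_i\,\E(1+|s_i|^2+|b_i|^2),
\end{multline*}
where $\mathcal K$ is the set of second indices and $d_i=\#\{k:(i,k)\in\mathcal P\}/(n\ell^3)$.
\end{lem}

\begin{proof}
Let $R=\eta n^{-1/3}$, with $\eta$ small, and let $\mathcal S=\{R/2<|x|<R\}$. For $t\ge R/2$ and functions $f,\gamma$ on $(0,t)$,
\begin{equation}\label{radial}
\int_0^t\big(2(f'-\gamma f)^2+v^nf^2\big)r^2dr\ge\frac g{4\pi n}\exp\Big(-2\int_0^t|\gamma|\Big)f(t)^2 .
\end{equation}
Indeed, apply \eqref{scat} to $f(r)\exp(\int_r^t\gamma)$, extended by a constant for $r>t$.

For $(i,k)\in\mathcal P$ write $x_i=y+r\omega/2$ and $x_k=y-r\omega/2$, with $|\omega|=1$. Restrict to $r<R$ and to centres $y$ at distance more than $2R$ from $\partial q$ and from the other particles. In any configuration, a particle belongs to at most one such pair. If $f(r)=\psi$ and $\gamma=\omega\cdot(b_i-b_k)/2$, then
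\[
|\nabla_i\psi-b_i\psi|^2+|\nabla_k\psi-b_k\psi|^2\ge2(f'-\gamma f)^2 .
\]
Average \eqref{radial} over $t\in(R/2,R)$ with weight $t^2$, and integrate in the other variables. The left side of the lemma is then at least $\sum_k\E U_k$, where
\[
U_k=\sum_{i:(i,k)\in\mathcal P}\frac{g_{j(i)j(k)}}{n|\mathcal S|}\,1_{\mathcal S}(x_k-x_i)\,1_{\mathcal I_{ik}}\exp\Big(-\beta R-2\,l_i\Big(\frac{x_k-x_i}{|x_k-x_i|}\Big)\Big).
\]
Here $l_i(\omega)=\int_0^R|b_i(x_i+r\omega)|\,dr$, with the other variables fixed, and $\mathcal I_{ik}$ is the event that $x_i$ is at distance more than $3R$ from $\partial q$ and from all particles other than $i,k$.

At most one term of $U_k$ is nonzero, so $U_k\le C\eta^{-3}$. By the $L^1$ Poincar\'e inequality for $\psi^2$ in $x_k$, replacing $U_k$ by its average over $x_k\in q$ changes $\E U_k$ by at most $C\eta^{-3}\ell\,\E|s_k|$. This average is at least
\[
\sum_{i:(i,k)\in\mathcal P}\frac{g_{j(i)j(k)}}{n\ell^3}\Big(1_{\mathcal I_{ik}}\Big(1-\frac1{2\pi}\int_{\mathbb S^2}\min(1,l_i(\omega))\,d\omega\Big)-\beta R\Big).
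\]
If $\mathcal I_{ik}$ fails, $x_i$ lies in a set of relative volume at most $C(\beta\eta^3+R/\ell)$. Sobolev's inequality in $x_i$ gives
\[
\PP(\mathcal I_{ik}^c)\le C(\beta\eta^3+R/\ell)^{2/3}\big(1+\ell^2\E|s_i|^2\big).
\]
On $\mathcal I_{ik}$, compare $\psi(x_i)$ with the minimum of $\psi$ on the segment:
\[
\psi(x_i)\min(1,l_i(\omega))\le\int_0^R\big(|b_i|\psi+|\nabla_i\psi|\big)(x_i+r\omega)\,dr .
\]
Hence $\E[1_{\mathcal I_{ik}}\min(1,l_i(\omega))]\le R\,\E(1+|s_i|^2+|b_i|^2)$. It remains to choose $\eta$, then $\ell$, then $n$.
\end{proof}

\subsection{The local lower bound}
Put $|\nu|=\nu_1+\nu_2$ and $W_\beta(\nu)=\min\{W(\nu),\frac12+\beta|\nu|\}$.

\begin{lem}\label{lemCube}
We have $p_j=(\frac12+o(1))n$. Given $\tau,\beta>0$, for each sufficiently small $\ell$, every cube $q$ of side $\ell$ and every state satisfy
\begin{equation}\label{cube}
K(q)+\tau S(q)\ge n|q|\,\E W_\beta(\nu(q))+\E\sum_{x_i\in q}\big(2b_{j(i)}\cdot s_i-|b_{j(i)}|^2\big).
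\end{equation}
Here $b_1,b_2$ are any vectors of length at most $\beta$, which may depend on $\nu(q)$.
\end{lem}

\begin{proof}
We first prove \eqref{cube} with $p$ replaced by $n/2$. Condition on which particles lie in $q$ and on the positions of the others, and discard the interactions with the latter. Fix a large $\beta'\ge\beta$, and use Lemma \ref{lemDyson} with $\beta'$ and a sufficiently small error parameter.

If $|\nu(q)|\le\beta'$, take all pairs. The main term is $n|q|(\frac12\sum g_{jj'}\nu_j\nu_{j'}-o(1))$. Since $W=\frac12\sum g_{jj'}\nu_j\nu_{j'}-\sum\sqrt{g_{jj}}\,\nu_j+\frac12$, we get \eqref{cube}. Otherwise, divide the particles into groups with between $\beta'n|q|/3$ and $\beta'n|q|$ members, and discard the interactions between groups. The main term is at least $c\beta'$ per particle, which suffices when $\beta'$ is large.

Now take $b_j=0$ and $\beta=1$. As $W_1\ge|\nu|-C$, we have $\E\sum_jN_j(q)\le K(q)+\tau S(q)+Cn|q|$. For small $\tau$ this implies $S(q)\le CK(q)+C'n|q|$. Together with $K(q)\ge-\tau S(q)$, it gives $K(q)\ge-C\tau n|q|$. Summing over cubes yields $p_j\le(\frac12+o(1))n$. The reverse inequality follows from Proposition \ref{proGlue} with $O=\T$ and a constant profile. We may therefore restore $p$.
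\end{proof}

Subdividing and letting $\tau\to0$, we see that every cube $q$ of fixed size satisfies
\begin{equation}\label{basic}
K(q)\ge-o(n),\qquad S(q)\le C\big(K(q)+n|q|\big).
\end{equation}
Both \eqref{cube} and \eqref{basic} also hold for $K_j,S_j$, with the other species omitted. On the $j$-th axis, $W_1$ is at least a constant times the convex function $(\sqrt{\nu_j}-u_j^*)^2$. So, in the same way,
\begin{equation}\label{dev}
n|q|\,\E\Big(\sqrt{\nu_j(q)}-u_j^*\Big)^2\le CK_j(q)+o(1)S_j(q).
\end{equation}
By \eqref{basic}, the supremum defining $p_j$ is attained by a translation invariant state with a fixed number of particles. We call it a \emph{pure ground state}. For such a state the measure $K_j$ vanishes, $S_j\le Cn\,dx$, and the density is $(\nu_j^*+o(1))n$.

\subsection{Local limits}
Given weights $w:\T\to[0,1]$, we call a sequence of states \emph{almost minimizing} for $\int w\,dK$ if it is within $o(n)$ of the infimum. In the next lemma, $U$ is a fixed open cube or $\R^3$; bounded subsets of $\R^3$ are identified with subsets of $\T$.

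\begin{lem}\label{lemLimit}
Consider states with $S(U')=O(n)$ for all bounded $U'\subset U$, and their empirical measures $n^{-1}N_j(\cdot)$ in the vague topology on $U$.

\emph{(a)} Suppose that these measures converge in probability to nonrandom limits. Then the limits are $u_j^2\,dx$ with $0\le u_j\in H^1_{\rm loc}$. Moreover $\rho_j/n\to u_j^2$ in $L^1$ on bounded sets, and $N_j(q)/n\to\int_qu_j^2$ in mean for cubes $q\Subset U$. If $K/n\to\kappa$ vaguely, then
\begin{equation}\label{liminf}
\kappa\ge\big(|\nabla u|^2+W(u^2)\big)dx,
\end{equation}
and $\liminf K(U')/n\ge\kappa(U')$ for bounded open $U'$, while $\limsup K(U')/n\le\kappa(U')$ for compact $U'$.

\emph{(b)} Suppose that the states are almost minimizing and that their empirical measures converge in law. Every point in the support of the limit law is the nonrandom limit of almost minimizing states of the form $\chi\Psi/\|\chi\Psi\|$.

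The same statements hold for one species.
\end{lem}

\begin{proof}
(a) The kinetic energy density dominates $|\nabla\sqrt{\rho_j}|^2$. So, along a subsequence and on bounded cubes, $\sqrt{\rho_j/n}\to u_j$ weakly in $H^1$ and strongly in $L^2$. Since $|\nu|\le C_\beta+W_\beta/\beta$ for every $\beta$, \eqref{cube} shows that $N_j(q)/n$ is uniformly integrable. This identifies the limits. The assertions on open and compact sets hold because $K+\sum\mu_j\rho_j\,dx$ is a positive measure.

Apply \eqref{cube} to the cube centred at $x$, with nonrandom $b_j(x)$ depending smoothly on $x$. Note that $2\E\sum_{x_i\in q,\,j(i)=j}s_i=\int_q\nabla\rho_j$. Integrate against a nonnegative test function, and let $n\to\infty$, $\ell\to0$, $\tau\to0$, $\beta\to\infty$ in this order. We get
\[
\kappa\ge\Big(W(u^2)+\sum_j\big(2u_j\,b_j\cdot\nabla u_j-|b_j|^2u_j^2\big)\Big)dx .
\]
Optimizing over $b_j$ gives \eqref{liminf}.

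(b) Given a neighbourhood of the point, choose $\chi=\sin\vartheta$, where $\vartheta\in[0,\pi/2]$ is a smooth function of finitely many smooth averages of the empirical measures. We take $\vartheta=\pi/2$ near the point and $\vartheta=0$ outside the neighbourhood. Then $\|\chi\Psi\|$ is bounded away from zero. The IMS error for the partition $(\sin\vartheta,\cos\vartheta)$ is at most $\E\sum_i|\nabla_i\vartheta|^2=O(1/n)$. Thus $\chi\Psi/\|\chi\Psi\|$ is almost minimizing. Shrink the neighbourhood by a diagonal argument.
\end{proof}

\section{The pure phases}\label{secPure}
In this section there is only one species. We omit its index, and $W$ denotes the restriction of \eqref{W} to its axis.

\subsection{Minimizers of a weighted energy}

\begin{lem}\label{lemWeighted}
Fix $\ell$ and $\eps$. Let the weights $w:\T\to[\eps,1]$ be constant on $\ell$-cubes, and let $\Psi$ be almost minimizing for $\int w\,dK$. Then $K(q)=o(n)$, uniformly over the $\ell$-cubes $q$.
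\end{lem}

\begin{proof}
Constants may depend on $\eps$. Write $Q_r(z)=z+(-r,r)^3$ for $z\in\Z^3$.

\textbf{Step 1.} We show that $\sup_zS(Q_1(z))=O(n)$. For an integer $r$, apply Lemma \ref{lemCut} with nothing added, $\vartheta=\pi/2$ on $Q_r$ and $\vartheta=0$ outside $Q_{r+1}$. The measure $K$ does not increase outside $Q_{r+1}$. Almost minimality and \eqref{basic} give
\[
S(Q_{r+1})\le CS(Q_{r+1}\setminus Q_r)+Cnr^3 .
\]
Thus $S(Q_r)\le\theta S(Q_{r+1})+nr^3$, with $\theta<1$. By iteration,
\[
S(Q_1(z))\le C\theta^rr^3\sup_{z'}S(Q_1(z'))+C_rn ,
\]
and a large fixed $r$ proves the claim.

\textbf{Step 2.} Suppose that the empirical measures on $\R^3$ have a nonrandom limit $u^2dx$. Pass to a subsequence such that $K/n\to\kappa$ and $S/n\to\varsigma$ vaguely. We claim that, for integers $r$ and $Q_r=Q_r(0)$,
\begin{equation}\label{holefill}
\kappa(Q_r)\le C\kappa(Q_{r+3}\setminus Q_r).
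\end{equation}
Use a cutoff to interpolate between $u^*$ on $Q_r$ and $u$ outside $Q_{r+1}$. Since $u\ge0$, we have $(u-u^*)^2\le CW(u^2)$. By \eqref{liminf}, the resulting function $\tilde u$ satisfies
\[
\int_{Q_{r+3}}|\nabla\tilde u|^2+W(\tilde u^2)\le C\kappa(Q_{r+3}\setminus Q_r).
\]
Take a small $\delta$ dividing $\ell$. Choose $t\in\delta\Z\cap(r+\frac54,r+\frac74)$ such that $Z=\{d_\infty(\cdot,\partial Q_t)\le3\delta\}$ has $\varsigma(Z)\le C_r\delta$. Apply Proposition \ref{proGlue} to $\Psi$ and $F=\T\setminus Q_t$, with a Lipschitz $\phi\ge0$ close to $\tilde u$ in $H^1(Q_{r+3})$. Almost minimality and \eqref{basic} yield
\[
\eps\,\kappa(Q_r)\le\int_{Q_t}|\nabla\phi|^2+W(\phi^2)+C\limsup\mathcal R/n .
\]
Let $\phi\to\tilde u$. On each $\delta$-cube,
\[
\int_q\Big(\Big(\frac1{|q|}\int_qu^2\Big)^{1/2}-u\Big)^2\le C\delta^2\int_q|\nabla u|^2 .
\]
So, by Lemma \ref{lemLimit}(a), the term containing $\mathcal R$ becomes at most $C\varsigma(Z)+C\int_Z(|\nabla u|^2+u^4)$. This tends to zero with $\delta$, which proves \eqref{holefill}.

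It follows that $\kappa(Q_r)\le\theta'\kappa(Q_{r+3})$ with $\theta'<1$. Step 1 gives $\kappa(Q_r)\le Cr^3$. Therefore $\kappa=0$, and $u=u^*$.

\textbf{Step 3.} If the lemma fails, translate and pass to a subsequence so that $K(q)\ge cn$ for a fixed $q$. By Step 1 we may assume that the empirical measures converge in law. By Lemma \ref{lemLimit}(b) and Step 2, the support of the limit law is $\{\nu^*dx\}$. Hence Step 2 applies to the original states, a contradiction.
\end{proof}

\subsection{A lower bound with no volume error}

\begin{pro}\label{proLS}
Fix $\ell$ and $\eps>0$. For every union $G$ of $\ell$-cubes and every state,
\begin{equation}\label{LS}
K(G)\ge-\eps\,S(G^+\setminus G).
\end{equation}
\end{pro}

\begin{proof}
We may assume that $B=G^+\setminus G$ is not empty. Let $w=\eps$ on $B$ and $w=1$ elsewhere. For a state within $1$ of the infimum of $\int w\,dK$, Lemma \ref{lemWeighted} gives
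\[
\int w\,dK=K(\T)-(1-\eps)K(B)\ge-o(n)|B| .
\]
Here we used the exact inequality $K(\T)\ge0$. Consequently \emph{every} state satisfies
\begin{equation}\label{LS0}
K(B^c)+\eps K(B)\ge-\eps n|B| .
\end{equation}

Let $d=d_\infty(\cdot,G)$. Cut the given state so as to keep all its particles in $\{d\le\ell/5\}$ and none in $\{d\ge2\ell/5\}$. Cut a pure ground state so as to keep none in $\{d\le3\ell/5\}$ and all in $\{d\ge4\ell/5\}$. Superpose the two independently. By Lemma \ref{lemCut}, the new state has
\[
K'(G)\le K(G),\qquad K'(\T\setminus G^+)\le0,\qquad K'(B)\le C_\ell S(B).
\]
Apply \eqref{LS0} to it, and rename $\eps$.
\end{proof}

\subsection{The cost of cutting a ground state}

\begin{lem}\label{lemCost}
Let $F$ be a union of unit cubes whose boundary has area at most $AL^2$, and suppose that $K(\T)=o(nL^2)$. Fix $\delta$, and define $Z$ and $\mathcal R$ as in Proposition \ref{proGlue}, with $\phi=u^*$ on $Z$. Then
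\[
K(F\setminus Z)\le o(nL^2),\qquad \mathcal R\le(CA\delta+o(1))nL^2 .
\]
\end{lem}

\begin{proof}
Let $G$ be a union of $\delta$-cubes of volume $O(L^2)$. By \eqref{LS} for $G^c$, we have $K(G)\le K(\T)+o(1)S(G)$. With \eqref{basic}, this gives
\[
K(G)\le o(nL^2),\qquad S(G)\le Cn|G|+o(nL^2).
\]
The bound on $\mathcal R$ follows from the case $G=Z$ and \eqref{dev}. For the other bound, apply \eqref{LS} to the complement of $F\setminus Z$. Its error term involves a set $G$ of the above kind.
\end{proof}

\begin{lem}\label{lemSize}
Let $p^\infty$ be the infinite volume pressure at the same $n$ and $\mu$. Then $p^L-p^\infty=o(n/L)$.
\end{lem}

\begin{proof}
Let $\{L',L''\}=\{L,2L\}$. Divide the torus of side $L'$ into cubes of side $L$, and let the $F_a$ be the concentric cubes of side $L-2$. Attach to each a pure ground state of the torus of side $L''$, and take $\phi=u^*$. Proposition \ref{proGlue} and Lemma \ref{lemCost} give $-p^{L'}\le-p^{L''}+(C\delta+o(1))n/L$. Hence $p^L-p^{2L}=o(n/L)$. This holds along every admissible sequence, so it holds uniformly in $k$ with $2^kL$ in place of $L$. Sum over $k\ge0$.
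\end{proof}

\section{The cost of impurities}\label{secImp}

\begin{pro}\label{proImp}
There are $\delta_0,c>0$ with the following property. Fix $\eps>0$. Let $G$ be a union of unit cubes, and consider a state in which each of them almost surely contains at most $2\delta_0n$ particles of species $2$. Then
\begin{equation}\label{imp}
K(G)\ge c\,\E N_2(G)-\eps S(G^+\setminus G).
\end{equation}
The same holds with the species exchanged.
\end{pro}

\begin{proof}
By \eqref{immis}, $g_{12}\nu_1^*>\sqrt{g_{22}}$. So there are $\theta\in(0,\frac12)$ and $c,C_0>0$ such that
\begin{equation}\label{gap}
(1-2\theta)g_{12}\min(\nu,\nu_1^*)+C_0W_1(\nu,0)\ge\sqrt{g_{22}}+2c\qquad\text{for all }\nu\ge0 .
\end{equation}
We choose $\tau$ small in terms of these constants, then $\ell$ for Lemmas \ref{lemDyson} and \ref{lemCube}. We then choose $\delta_0$ so that
\[
\lambda_q=\theta^{-1}(C_0+1)\nu_2(q)\le1
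\]
for all $\ell$-cubes $q\subset G$. We may assume $\eps\le\tau$, and we may fix the particle numbers.

By Proposition \ref{proLS}, the form $\mathcal H=K_1(G)+\eps S_1(G^+\setminus G)$ is nonnegative. Since $p\ge p_1$, it is enough to prove that
\begin{equation}\label{impgoal}
\mathcal H+H_2(G)+V(G)\ge(\mu_2+c)\,\E N_2(G).
\end{equation}
We bound $\mathcal H$ in two ways. Inside expectations, $K_1(q)$ and $S_1(q)$ denote their values conditionally on the positions of species $2$.

First, freeze these positions. Apply \eqref{LS} to the union of the cubes with $\lambda_q\le t$, and integrate over $t\in(0,1)$. This gives
\begin{equation}\label{impA}
\theta\mathcal H\ge(C_0+1)\sum_{q\subset G}\E\big[\nu_2(q)\big(K_1(q)-\tau S_1(q)\big)\big].
\end{equation}

Second, add $\eps'$ times the total kinetic energy of species $1$ to $\mathcal H$. We obtain a uniformly elliptic form on $\T^{N_1}$ with bounded coefficients. Its ground state $\Psi_0$ is continuous, strictly positive and symmetric, and its lowest eigenvalue is nonnegative. The fields $b_i=\nabla_i\log\Psi_0$ do not depend on species $2$, and the ground state transformation gives
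\begin{equation}\label{impB}
\mathcal H+\eps'H_1(\T)\ge\mathcal D:=\E\sum_{x_i\in G,\ j(i)=1}|s_i-b_i|^2 .
\end{equation}

For each $q$, condition on which particles it contains. Select all those of species $2$, and $\min(N_1(q),\lceil\nu_1^*n|q|\rceil)$ of species $1$. Freeze all other positions. Apply Lemma \ref{lemDyson} to the mixed pairs, with the particles of species $2$ as second indices and with zero drift for them. Then $d_i=\nu_2(q)\le1$. Using $|b_i|^2\le2|s_i|^2+2|s_i-b_i|^2$ and summing over $q$, we find
\[
(1+2\tau)\big(\mathcal D+H_2(G)+V(G)\big)\ge\sum_q\E\Big[\nu_2(q)\Big(n|q|\big(g_{12}\min(\nu_1(q),\nu_1^*)-\tau\big)-3\tau S_1(q)\Big)\Big].
\]
Multiply by $1-2\theta$, noting that $(1-2\theta)(1+2\tau)\le1-\theta$. Use \eqref{impB}, let $\eps'\to0$, and add \eqref{impA}.

By \eqref{cube} and \eqref{basic}, conditionally on species $2$,
\[
(C_0+1)K_1(q)-(C_0+4)\tau S_1(q)\ge n|q|\big(C_0\E W_1(\nu_1(q),0)-C\tau\big).
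\]
By \eqref{gap}, the left side of \eqref{impgoal} is therefore at least $(\sqrt{g_{22}}+2c-C\tau)\E N_2(G)$. This proves \eqref{impgoal} for small $\tau$.
\end{proof}

From now on we fix $\delta_0$, so small that also $2\delta_0<\min_j\nu_j^*$.

\section{The cost of interfaces}\label{secContours}
In this section the particle numbers are fixed. We identify a unit cube with its centre $z$, and call two unit cubes neighbours if they touch. Fix a smooth $\zeta$ with values in $[0,1]$, equal to $1$ on $[-\frac12,\frac12]^3$, supported in $(-\frac32,\frac32)^3$, and such that $|\nabla\zeta|^2\le C\zeta$. Put
\[
y_j(z)=\frac1n\sum_{j(i)=j}\zeta(x_i-z).
\]

\subsection{A prescribed arrangement of the phases}
Let $\Pi=(D_0,D_1,D_2)$ be a partition of $\T$ into unions of unit cubes. A state is \emph{compatible} with $\Pi$ if, almost surely,
\[
y_2\le2\delta_0\ \text{ on }D_1,\qquad y_1\le2\delta_0\ \text{ on }D_2,\qquad y_1,y_2\ge\delta_0\ \text{ on }D_0 .
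\]
Let $\Gamma$ be the union of $D_0$ and of the cubes having a neighbour in another class. For integers $m$, put $B_m=\{d_\infty(\cdot,\Gamma)\le m\}$. Let
\[
M=N_2(D_1\setminus B_3)+N_1(D_2\setminus B_3)
\]
be the number of impurities.

\begin{pro}\label{proFixed}
Every compatible state satisfies
\begin{equation}\label{peierls}
S(B_3)+\E M\le CK(\T).
\end{equation}
Given $\eps>0$, there is a fixed $m$ such that, for every compatible state, $S(B_m)\le C_mK(\T)$ and there is a set $\Omega$, equal to $D_1$ outside $B_m$, with
\begin{equation}\label{sharp}
\sigma n\Per(\Omega)\le(1+\eps)K(\T).
\end{equation}
\end{pro}

\begin{proof}
\textbf{Step 1.} For $z\in\Gamma$, let $Q$ be the open cube of side $7$ centred at $z$. We claim that $K(Q)\ge cn$.

Otherwise, by \eqref{basic}, a subsequence is almost minimizing for $K(Q)$ and has $S(Q)=O(n)$. Lemma \ref{lemLimit}(b) gives compatible states with the same properties and a nonrandom limit. By \eqref{liminf}, this limit is constant on $Q$, equal to $(\nu_1^*,0)$ or to $(0,\nu_2^*)$. But among $z$ and its neighbours there is either a cube of $D_0$, or both a cube of $D_1$ and a cube of $D_2$. This contradicts compatibility.

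Take a maximal disjoint family of such cubes $Q$, and use \eqref{basic} on the rest of $B_3$. We get $K(B_3)\ge cn|B_3|$, and hence $S(B_3)\le CK(B_3)$. Proposition \ref{proImp}, applied to $D_1\setminus B_3$ and $D_2\setminus B_3$, now proves \eqref{peierls}. Apply it also to $D_j\setminus B_m$. Since $|B_m|\le C_m|B_3|$, we obtain for each fixed $m\ge3$
\begin{equation}\label{Bm}
S(B_m)\le C_mK(\T),\qquad K(B_m)\le(1+o(1))K(\T).
\end{equation}

\textbf{Step 2.} Given $\sigma'<\sigma$, there is a $C^2$ function $\Phi:[0,\infty)^2\to[0,\sigma']$, with compactly supported gradient, equal to $\sigma'$ near $(\nu_1^*,0)$ and to $0$ near $(0,\nu_2^*)$, such that
\begin{equation}\label{calib}
\sum_j\nu_j(\partial_j\Phi)^2\le W_\beta(\nu)\qquad\text{for large }\beta .
\end{equation}
Indeed, let $d(u)$ be the distance from $\{(0,\pm u_2^*)\}$ in the metric $2\sqrt{W(u^2)}\,|du|$. It is classical that $d(u_1^*,0)=\sigma$; see \cite{Ba}. Mollify $\min\{(d-\eta)_+,\sigma-2\eta\}$ and multiply it by a constant less than $1$. Its gradient is then at most $2\sqrt{W(u^2)}$. The result is smooth and even in each $u_j$, so it is a smooth function of $\nu=u^2$.

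\textbf{Step 3.} Let $q_x$ be the cube of side $\ell$ centred at $x$, and put $\bar\Phi(x)=\E\,\Phi(\nu(q_x))$. Translating the state instead of the cube, we get
\[
\nabla\bar\Phi(x)=2\,\E\sum_is_i\,\Phi(\nu(q_x)).
\]
The expectation of $s_i$ times a bounded function independent of $x_i$ is zero. We may therefore subtract, in the $i$-th term, the value of $\Phi$ with particle $i$ removed. For a unit vector $\xi$, this gives
\[
n|q_x|\,\xi\cdot\nabla\bar\Phi(x)=2\,\E\sum_{x_i\in q_x}b_{j(i)}\cdot s_i ,
\]
where $b_j=\xi\,(\partial_j\Phi(\nu(q_x))+o(1))$ is a function of $\nu(q_x)$. Hence \eqref{cube} and \eqref{calib} give
\begin{equation}\label{pointwise}
n\max\big\{|\nabla\bar\Phi(x)|,\ \E W_\beta(\nu(q_x))\big\}\le\frac{K(q_x)+2\tau S(q_x)}{|q_x|}.
\end{equation}
The integral of $K(q_x)/|q_x|$ over $B_{m-1}$ is $\int\psi\,dK$, where $0\le\psi\le1_{B_m}$ and $|\nabla\psi|\le C/\ell$. Approximating $1-\psi$ by step functions and using \eqref{basic}, we bound it by $K(B_m)+o(1)S(B_m)$. By \eqref{Bm}, the right side of \eqref{pointwise} has integral over $B_{m-1}$ at most $(1+C_m\tau)K(\T)$.

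Take a cutoff $\varphi$, equal to $1$ on $B_4$ and to $0$ outside $B_{m-1}$, with $|\nabla\varphi|\le C/m$. Put $\tilde\Phi=\varphi\bar\Phi+(1-\varphi)\sigma'1_{D_1}$. We have
\[
|\Phi-\sigma'|\le C_\Phi(W_\beta+\nu_2),\qquad |\Phi|\le C_\Phi(W_\beta+\nu_1).
\]
These control the term containing $\nabla\varphi$, and we obtain
\[
n\int|\nabla\tilde\Phi|\le\Big(1+\frac{C_\Phi}m\Big)(1+C_m\tau)K(\T)+\frac{C_\Phi}m\,\E M .
\]
By the coarea formula, some $\Omega=\{\tilde\Phi>t\}$ with $0<t<\sigma'$ satisfies $\sigma'\Per(\Omega)\le\int|\nabla\tilde\Phi|$. Use \eqref{peierls}, and choose $\sigma'$, then $m$, then $\tau$.
\end{proof}

\subsection{Localization in configuration space}

\begin{pro}\label{proIMS}
The law of every state is a mixture $\Psi^2=\sum_\Pi\PP(\Pi)(\Psi^\Pi)^2$, where $\Psi^\Pi$ is compatible with $\Pi$ and
\begin{equation}\label{IMS}
0\le\sum_\Pi\PP(\Pi)K^\Pi(\T)\le(1+o(1))K(\T)+o(1).
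\end{equation}
In particular, $K(\T)\ge-1$.
\end{pro}

\begin{proof}
Fix a smooth $\vartheta:\R\to[0,\pi/2]$, equal to $0$ below $\delta_0$ and to $\pi/2$ above $2\delta_0$. Given the configuration, draw independent labels $\lambda_j(z)\in\{0,1\}$, where $\lambda_j(z)=1$ with probability $\sin^2\vartheta(y_j(z))$. Let $D_0=\{\lambda_1=\lambda_2=1\}$. Let $D_2$ be the union of those connected components of $\{\lambda_1=0\}$ which contain a cube with $\lambda_2=1$. Let $D_1$ be the rest, so that $\lambda_2=0$ on $D_1$.

Let $\chi_\Pi^2$ be the conditional probability of obtaining $\Pi$. Then $\chi_\Pi$ is Lipschitz, $\sum\chi_\Pi^2=1$, and $\Psi^\Pi=\chi_\Pi\Psi/\|\chi_\Pi\Psi\|$ is compatible. The IMS formula reads
\[
\sum_\Pi\PP(\Pi)K^\Pi(\T)=K(\T)+\E\sum_\Pi\sum_i|\nabla_i\chi_\Pi|^2 .
\]

Call a label \emph{pivotal} if changing it alone changes $\Pi$. Fix a label, with angle $\vartheta$. Let $P_b$ be the probability, when its value is set to $b$, that it is pivotal and that the partition is $\Pi$. Then
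\[
\partial_\vartheta\chi_\Pi^2=2\sin\vartheta\cos\vartheta\,(P_1-P_0),\qquad \chi_\Pi^2\ge P_1\sin^2\vartheta+P_0\cos^2\vartheta .
\]
So $|\partial_\vartheta\chi_\Pi|^2\le P_0+P_1$, whose sum over $\Pi$ is twice the probability of being pivotal. Each particle affects at most $27$ labels, and
\[
\sum_i|\nabla_i\vartheta(y_j(z))|^2\le\frac Cn\,1_{\{y_j(z)\ge\delta_0\}} .
\]
Hence the IMS error is at most $C/n$ times the expected number of pivotal labels with $y_j(z)\ge\delta_0$.

We count these labels in a given outcome.
\begin{itemize}
\item There are at most $C|B_3|$ labels in $B_4$.
\item There are at most $CM/n$ labels with $y_j(z)\ge\delta_0$ and $z\in D_{3-j}\setminus B_4$.
\item A label $\lambda_1(z)$ with $z\in D_1\setminus B_4$ is not pivotal. Changing it only merges or splits components on which $\lambda_2=0$.
\item A label $\lambda_2(z)$ with $z\in D_2$ is pivotal only if $z$ is the sole cube of its component with $\lambda_2=1$. Every component of $D_2$ meets $\Gamma$, unless it is all of $\T$.
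\end{itemize}
The error is thus at most $\frac Cn(1+\E|B_3|+\E M)$. By \eqref{peierls}, this is at most $\frac Cn(1+\sum_\Pi\PP(\Pi)K^\Pi(\T))$, and \eqref{IMS} follows.
\end{proof}

\section{Phase separation: Proof of Theorem \ref{thmSep}}\label{secSep}
We return to the original units, so that $\rho_j$ is again a number. Let $P_j^\sL(\sm)$ be the pressure of the pure gas $j$ at chemical potential $\sm$. Thus $p_j^L(\mu_j)=n^5P_j^\sL(\mu_j/n^2)$. For small $\sm$, its limit $P_j^\infty$ as $\sL\to\infty$ is the Legendre transform of the pure energy density. By Lemma \ref{lemCube},
\begin{equation}\label{pressure}
P_j^\sL(\sm)=(1+o(1))\frac{\sm^2}{2g_{jj}}\qquad\text{as }\sm\to0,\ \sm\sL^2\to\infty ,
\end{equation}
and this includes $\sL=\infty$.

\begin{lem}\label{lemLever}
Let $\rho_1,\rho_2>0$, with $\varrho\to0$ and $\varrho\sL^2\to\infty$, where $\sL=\infty$ is allowed. There are $\sm_j=(1+o(1))\sqrt{g_{jj}}\,\varrho$, $\alpha'\in(0,1)$ and $\bar\rho_j\in\partial P_j^\sL(\sm_j)$ such that
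\[
P_1^\sL(\sm_1)=P_2^\sL(\sm_2),\qquad \rho_1=\alpha'\bar\rho_1,\qquad \rho_2=(1-\alpha')\bar\rho_2 .
\]
\end{lem}

\begin{proof}
Let $\sm_j(P)$ be the concave inverse of $P_j^\sL$. Maximize $\rho_1\sm_1(P)+\rho_2\sm_2(P)-P$ over $[\varrho^2/4,\varrho^2]$. By \eqref{pressure}, the maximum is at an interior point $P=(\frac12+o(1))\varrho^2$. The optimality condition is $\rho_1/\bar\rho_1+\rho_2/\bar\rho_2=1$ for some $\bar\rho_j\in\partial P_j^\sL(\sm_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmSep}]
Propositions \ref{proFixed} and \ref{proIMS} hold along every admissible sequence. Hence there is $\eta>0$ such that
\begin{equation}\label{fixedn}
\E\big(|B_3|+M\big)\le C\big(K(\T)+1\big)
\end{equation}
for all states, whenever $n,L\ge1/\eta$ and $|\mu_j-\sqrt{g_{jj}}|\le\eta$. Here the expectation includes the random partition. Letting $L\to\infty$ in $K(\T)\ge-1$ gives
\begin{equation}\label{support}
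e(\rho_1,\rho_2)\ge\sm_1\rho_1+\sm_2\rho_2-\max_jP_j^\infty(\sm_j),\qquad \sm_j=\mu_j/n^2 .
\end{equation}

Fix small $\rho_1,\rho_2$, and take $\sm_j$ from Lemma \ref{lemLever} with $\sL=\infty$. The choice $n=\sL/\lceil\varrho^{1/2}\sL\rceil$ meets the above conditions for large $\sL$. The right side of \eqref{support} equals $\alpha'e(\bar\rho_1,0)+(1-\alpha')e(0,\bar\rho_2)$. Convexity gives the opposite inequality for every $\alpha$. This proves \eqref{maxwell}, and shows that equality holds in \eqref{support}.

Consequently the ground states have $K(\T)=o(L^3)$ as $\sL\to\infty$ at these fixed densities. By \eqref{fixedn}, $\E(|B_3|+M)=o(L^3)$. A ball of radius $R$ containing both species either meets $B_3$ or contains a particle counted by $M$. The centres of such balls fill a volume at most $C_R(|B_3|+M)$. Translation invariance completes the proof.
\end{proof}

\section{The interface tension: Proof of Theorems \ref{thmMain} and \ref{thmShape}}\label{secMain}
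Assume \eqref{regime}. Put $L=\lceil\varrho^{1/2}\sL\rceil$ and $n=\sL/L$, so that
\[
\frac{N_1}{nL^3}\to\alpha\nu_1^*,\qquad\frac{N_2}{nL^3}\to(1-\alpha)\nu_2^* .
\]
With $\mathcal E=n^2\big(E_\sL(N_1,N_2)-e(\rho_1,\rho_2)\sL^3\big)$, we must show that $\mathcal E=(\sigma I(\alpha)+o(1))nL^2$.

\subsection{The upper bound}
We glue pure ground states to a wall. Some care is needed, because the particle numbers must be correct up to $o(nL^2)$.

\subsubsection{The wall}
Fix $\eps>0$ and a smooth set $\Omega_0\subset\R^3/\Z^3$ of volume $\alpha$ and perimeter $A\le I(\alpha)+\eps$. Fix a nonnegative Lipschitz profile $\psi$, with energy at most $\sigma+\eps$ in \eqref{sigma}, which equals its limits for $|t|\ge t_0$. Let
\[
\gamma_1=\int_\R\big(\psi_1^2-\nu_1^*1_{\{t>0\}}\big),\qquad \gamma_2=\int_\R\big(\psi_2^2-\nu_2^*1_{\{t<0\}}\big).
\]
Apply Lemma \ref{lemLever}, at finite $\sL$, to the particle numbers $N_j-\gamma_jAnL^2$. In rescaled units we obtain admissible $\mu_j$ with $p_1=p_2$, and $\bar\rho_j\in\partial p_j^L(\mu_j)$, such that
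\begin{equation}\label{count}
N_1=\alpha'\bar\rho_1L^3+\gamma_1AnL^2,\qquad N_2=(1-\alpha')\bar\rho_2L^3+\gamma_2AnL^2 .
\end{equation}
Locally, $p_j^L$ is a maximum of finitely many affine functions. So $\bar\rho_j$ is a convex combination of the densities of two pure ground states. Both densities are $(\nu_j^*+o(1))n$, and therefore $\alpha'\to\alpha$.

Let $\Omega/L$ be the parallel set of $\Omega_0$ with volume $\alpha'$. Put $\phi=\psi\circ d$, where $d$ is the signed Euclidean distance to $\partial\Omega$, positive inside.

\subsubsection{The bulk}
Cut each of $\Omega$ and $\Omega^c$ into two parts by parallel planes, with volume fractions given by these convex combinations. Call the parts $\Omega_a$. Let $\Psi_*^a$ be the corresponding pure ground states, with densities $\rho_*^a$. Let $F_a$ be the union of the unit cubes at $d_\infty$-distance at least $t_0+2$ from $\Omega_a^c$. The volume of $\T\setminus\bigcup F_a$ and the areas of the $\partial F_a$ are $O(L^2)$. Fix a small $\delta$.

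We suppress the fluctuations of the particle number in $F_a$ as follows. Let $N=\rho_*^aL^3$, and put
\[
Y=\sum_i\cos^2\vartheta_a(x_i)-\rho_*^a\int\cos^2\vartheta_a,\qquad \chi=e^{-|Y|/\sqrt N},\qquad \Psi^a=\frac{\chi\Psi^a_*}{\|\chi\Psi_*^a\|}.
\]
The eigenvalue equation for $\Psi_*^a$ gives
\[
K^a_{j_a}(\T)=\E^a\sum_i|\nabla_i\log\chi|^2\le C\delta^{-2},
\]
so Lemma \ref{lemCost} applies to $\Psi^a$.

The average of $Y$ over the translates of any configuration is zero. Hence $Y$ vanishes at some translate, and $|Y|\le1$ at all translates within distance $c\delta/N$ of it. Since $\Psi_*^a$ is translation invariant, $\|\chi\Psi_*^a\|^2\ge c(\delta/NL)^3$. As $\E^a\chi^{-2}=\|\chi\Psi_*^a\|^{-2}$, Jensen's inequality gives
\begin{equation}\label{fluct}
\E^a|Y|\le C\sqrt N\log(NL/\delta)=o(nL^2).
\end{equation}

\subsubsection{The energy and the particle numbers}
Glue the states $\Psi^a$ to the profile $\phi$. By Proposition \ref{proGlue} and Lemma \ref{lemCost}, the resulting state satisfies
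\begin{equation}\label{trial}
K(\T)\le\big((\sigma+\eps)A+C_\eps\delta+o(1)\big)nL^2 .
\end{equation}
The random deletions change the particle numbers from their conditional means by $O(\sqrt{nL^3})$. By \eqref{fluct} and Proposition \ref{proGlue}(iv), $N_j(\T)$ thus differs in mean by $o(nL^2)$ from
\[
\sum_{j_a=j}\rho_*^a\int\cos^2\vartheta_a+n\int\Big(1-\sum_a\cos^2\vartheta_a\Big)\phi_j^2=\sum_{j_a=j}\rho_*^a|\Omega_a|+\gamma_jAnL^2+o(nL^2).
\]
By \eqref{count}, we conclude that $\E|N_j(\T)-N_j|=o(nL^2)$.

Removing a particle does not increase $E_\sL$. Adding one with a constant wave function increases $n^2E_\sL$ by at most $C$, as long as there are $O(nL^3)$ particles. Symmetry need not be imposed here, since the unrestricted ground state is positive and hence symmetric. Therefore, for all $N_1',N_2'$,
\[
n^2E_\sL(N_1,N_2)\le n^2E_\sL(N_1',N_2')+C\sum_j|N_j-N_j'| .
\]
Averaging over the sectors of the glued state, we get
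\[
n^2E_\sL(N_1,N_2)-\mu_1N_1-\mu_2N_2+pL^3\le K(\T)+o(nL^2).
\]
By \eqref{support} and Lemma \ref{lemSize}, the left side is at least $\mathcal E-o(nL^2)$. Letting $\delta\to0$ and then $\eps\to0$ in \eqref{trial} proves
\begin{equation}\label{upper}
\mathcal E\le(\sigma I(\alpha)+o(1))nL^2 .
\end{equation}

\subsection{The lower bound and the shape of the phases}
Now take $\mu_j$ from Lemma \ref{lemLever} with $\sL=\infty$, so that equality holds in \eqref{support}. By Lemma \ref{lemSize}, the ground state satisfies
\[
K(\T)=\mathcal E+o(nL^2)\le CnL^2 .
\]
Fix $\eps>0$. Propositions \ref{proFixed} and \ref{proIMS} give a random set $\Omega$, defined jointly with the configuration, such that
\begin{equation}\label{lower}
\sigma n\,\E\Per(\Omega)\le(1+\eps)\mathcal E+o(nL^2).
\end{equation}
They also show that the averages of $S(B_m)$ and of $M$ are $O(nL^2)$.

Summing \eqref{cube} over all $\ell$-cubes gives $\sum_q|q|\,\E W_1(\nu(q))\le(C\tau+o(1))L^3$. For every $\eta>0$,
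\[
|\nu_1-\nu_1^*|+\nu_2\le\eta+C_\eta\big(W_1(\nu)+\nu_2\big).
\]
Use this in $D_1\setminus B_m$, the symmetric inequality in $D_2\setminus B_m$, and the bound on $S(B_m)$ in the remaining cubes. Letting $\tau\to0$ and then $\eta\to0$, we obtain, with a sum over the unit cubes,
\begin{equation}\label{close}
\E\sum_Q\Big(\big|\nu_1(Q)-\nu_1^*|Q\cap\Omega|\big|+\big|\nu_2(Q)-\nu_2^*|Q\setminus\Omega|\big|\Big)=o(L^3).
\end{equation}
In particular, $|\Omega|/L^3\to\alpha$ in probability. Since $I$ is lower semicontinuous, $\E\Per(\Omega)\ge(I(\alpha)-o(1))L^2$. Together with \eqref{lower} and \eqref{upper}, this proves Theorem \ref{thmMain}.

Finally, let $\eps\to0$ slowly along the sequence, so that \eqref{close} still holds. Then $\E\Per(\Omega/L)\le I(\alpha)+o(1)$, while $\Per(\Omega/L)\ge I(\alpha)-o(1)$ with probability tending to one. So $\Per(\Omega/L)\to I(\alpha)$ in probability. By compactness in $BV$, the $L^1$ distance from $\Omega/L$ to the isoperimetric sets of volume $\alpha$ tends to zero in probability. With \eqref{close}, this proves Theorem \ref{thmShape}. \qed

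\end{document}
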